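\documentclass[a4paper,11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}
\usepackage[hmargin=1.165in,vmargin=1.22in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem*{thmQuot}{Special Case of Theorem \ref{thm:hyp}}
\newtheorem*{corMfd}{Corollary \ref{cor:mfd}}
\newtheorem*{corFlats}{Special Case of Corollary \ref{cor:flats}}
\newtheorem*{thmCT}{Theorem \ref{thm:CT}}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\newtheorem{notation}[thm]{Notation}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\p}{\partial}
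\DeclareMathOperator{\CAT}{CAT}
\DeclareMathOperator{\FP}{FP}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Aut}{Aut}

\title[Quotients and Cannon--Thurston maps]{Hyperbolic quotients and Cannon--Thurston maps for non-hyperbolic normal subgroups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Mosher proved that the quotient of a hyperbolic group by a hyperbolic normal subgroup is hyperbolic. We prove the same for every normal subgroup of type $\FP_\infty$ over $\Q$. No condition $\FP_n$ suffices. It follows that a closed negatively curved manifold never fibers over a torus of dimension at least two. The theorem extends to commensurated subgroups and has a version for relatively hyperbolic groups, including $\CAT(0)$ groups with isolated flats. In contrast, we show that finite generation is enough for a form of Mitra's theorem on the existence of Cannon--Thurston maps.
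\end{abstract}

\maketitle

\section{Introduction}

The fibered hyperbolic $3$-manifolds studied by Cannon and Thurston \cite{CT} are the model for a general theory of extensions
\[1\to K\to G\to Q\to 1\]
in which $G$ and the kernel $K$ are hyperbolic. Two theorems support this theory. Mosher \cite{mosher} proved that the quotient $Q$ is hyperbolic. Mitra (Mj) \cite{mitra} proved that the inclusion of $K$ extends to a continuous map $\p K\to\p G$, the Cannon--Thurston map. Both proofs rest on a quasi-isometric section $Q\to G$, which Mosher built from triples of points in $\p K$.

A normal subgroup of a hyperbolic group need not be hyperbolic, even if it has a finite classifying space, as Italiano--Martelli--Migliorini \cite{IMM} showed. For such a kernel Mosher's construction is unavailable, and under weaker finiteness conditions his theorem is false. Rips \cite{rips} realized every finitely presented group as a quotient with finitely generated kernel. Llosa Isenrich--Py \cite{LIP} realized $\Z^2$ as a quotient with kernel of type $F_n$, for every $n$. We prove that these examples cannot be improved to type $F_\infty$.

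\begin{thmQuot}
Let $G$ be a hyperbolic group, and let $K\triangleleft G$ be a normal subgroup of type $\FP_\infty(\Q)$. Then $G/K$ is hyperbolic.
\end{thmQuot}

To our knowledge, it was not known before even that $G/K$ cannot be $\Z^2$ when $K$ has a finite classifying space. The full statement requires only that $K$ be of type $\FP_n(R)$ with $H^n(K;RK)\neq0$, for some $n$ and some ring $R$. It also applies to commensurated subgroups. Hyperbolic commensurated subgroups are the subject of work of Lazarovich--Margolis--Mj \cite{LMM}.

\begin{corMfd}
Suppose a closed aspherical manifold with hyperbolic fundamental group is a smooth fiber bundle over a closed aspherical manifold $B$. Then $\pi_1(B)$ is hyperbolic. In particular, no closed negatively curved manifold fibers over a torus of dimension at least two.
\end{corMfd}

In constant curvature, the statement about tori can also be reached through the Euler characteristic and $L^2$-torsion; see \cite[Chapter 3]{luck}.

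Our starting point is the work of Beeker--Cordes--Gardam--Gupta--Stark \cite{BCGGS}, who studied extensions in which $G$ is $\CAT(0)$ with isolated flats and $K$ is either hyperbolic or $\CAT(0)$ with isolated flats. They showed that Cannon--Thurston maps to the visual boundary do not exist, and they proposed the Bowditch boundary as a replacement. A key step is their theorem that $\Out(K)$ has no purely atoroidal $\Z^2$ subgroup when $K$ is hyperbolic. Their work suggests two questions in which nothing is assumed about the geometry of the kernel.
\begin{enumerate}
\item Which quotients can occur?
\item In what form does the Cannon--Thurston map survive?
\end{enumerate}

For relatively hyperbolic $G$ and kernels of type $\FP(\Q)$, we address the first question in Theorem~\ref{thm:rel}. It says that a geodesic triangle in the quotient can fail to be thin only along boundedly many images of peripheral cosets. One consequence is the following.

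\begin{corFlats}
Let $G$ be a $\CAT(0)$ group with isolated flats, and suppose $G$ surjects onto $\Z^k$, where $k\geq2$, with kernel of type $\FP(\Q)$. Then some abelian subgroup of $G$ surjects onto a finite-index subgroup of $\Z^k$.
\end{corFlats}

For the second question, finite generation is enough. A finitely generated subgroup $K$ carries an \emph{inner metric}, in which two points are close if they are joined by a path in $K$ that is small in the Bowditch compactification of $G$. If $K$ is free, then the completion of this metric is compact exactly when the usual Cannon--Thurston map exists (Proposition~\ref{prop:free}). Thus compactness fails for the subgroup of Baker--Riley \cite{BR}.

\begin{thmCT}
Let $G$ be a non-elementary relatively hyperbolic group, and let $K$ be an infinite finitely generated commensurated subgroup. Then the inner completion of $K$ is compact, and the inclusion extends to a continuous $K$-equivariant map from the inner boundary of $K$ onto the Bowditch boundary of $G$.
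\end{thmCT}

Earlier relative results assume that the kernel is relatively hyperbolic and that the extension preserves cusps. In that setting Pal \cite{pal} constructed Cannon--Thurston maps, and Mj--Sardar \cite{mjsardar} studied hyperbolicity of the quotient.

\begin{remark}
We do not construct a quasi-isometric section, and we do not decide whether the quotient is always hyperbolic when $G$ is only relatively hyperbolic and $K$ is infinite. The inner boundary is defined using $G$. We do not prove that a Cannon--Thurston map exists on the Floyd or visual boundary of a non-hyperbolic kernel.
\end{remark}

\subsection*{Method of proof}

Consider the case that $G$ is hyperbolic, $Q=\Z^2$, and $K$ has a finite classifying space of minimal dimension. A chain in one coset of $K$ can be transported to an adjacent coset while moving a bounded distance. When we transport along a geodesic in $Q$, each cell spreads out along uniform quasi-geodesics of $G$.

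The two routes between opposite corners of a large square in $Q$ give chain homotopic maps. Since $G$ is hyperbolic, a quasi-geodesic over one route cannot have nearly the same endpoints as a quasi-geodesic over the other. Take a finitely supported cocycle representing a non-zero class in some $H^n(K;\Q K)$. Its two pullbacks are then cohomologous, yet their supports are far apart.

One square gives no contradiction. It does, however, express the class as a product with the coboundary of a cutoff function. With $n+1$ squares placed far from one another, the class is a product involving $n+1$ such coboundaries, which is impossible in degree $n$. This step (Proposition~\ref{prop:glue}) is modeled on the cup-length argument of Lusternik--Schnirelmann theory. In general the squares are replaced by copies of one fat triangle. Our use of chain maps of bounded displacement follows Kapovich--Kleiner \cite{KK} and Margolis \cite{margolis}. The lifts of geodesics play the role of the rails in Mitra's ladders \cite{mitra}.

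\section{Preliminaries}

Throughout, $G$ is a group with a finite symmetric generating set and word metric $d$. We write $B(r)$ for the closed ball of radius $r$ about the identity.

\subsection{Commensurated subgroups}

A subgroup $K\leq G$ is \emph{commensurated} if $K\cap gKg^{-1}$ has finite index in $K$ for all $g\in G$.

\begin{defn}
The \emph{coset graph} $\cQ$ of a commensurated subgroup $K$ has the left cosets of $K$ as vertices. Two distinct cosets are adjacent if they contain elements at distance one. Let $\pi\colon G\to\cQ$ be the projection.
\end{defn}

The graph $\cQ$ is connected and locally finite, the group $G$ acts transitively on its vertices, and $\pi$ is $1$-Lipschitz. Hence there are finitely many orbits of oriented edges, and the pointwise stabilizer of a finite edge path has finite index in the stabilizer of each of its vertices. If $K$ is normal, then $\cQ$ is a Cayley graph of $G/K$.

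\begin{defn}
Let $L\geq1$. An \emph{$L$-lift} of an edge path $(q_0,\dots,q_m)$ in $\cQ$ is a sequence $(x_0,\dots,x_m)$ in $G$ with $x_i\in q_i$ and $d(x_{i-1},x_i)\leq L$. An \emph{$L$-segment} is a finite sequence in $G$ with
\[|i-j|\leq d(x_i,x_j)\leq L|i-j|\quad\text{for all } i,j.\]
An \emph{$L$-polygon} is a cyclic sequence of $L$-segments, called \emph{sides}, each beginning where the previous one ends.
\end{defn}

Geodesics of $G$ are $L$-segments. Since $\pi$ is $1$-Lipschitz, so are $L$-lifts of geodesics of $\cQ$.

\subsection{Relatively hyperbolic groups}

Let $G$ be hyperbolic relative to a finite non-empty collection of subgroups $\cP$. A \emph{peripheral coset} is a left coset of a member of $\cP$. If $G$ is hyperbolic, we take $\cP$ to consist of the trivial subgroup. A $\CAT(0)$ group with isolated flats is hyperbolic relative to virtually abelian subgroups \cite{HK}.

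\begin{lemma}\label{lemma:polygon}
For all $L$ and $Z$ there is a constant $D_0=D_0(L,Z)$ with the following property. Let $J$ be a subsegment of a side of an $L$-polygon with at most $Z$ sides. If $J$ is at distance greater than $D_0$ from every other side, then $J$ lies within distance $D_0$ of a peripheral coset.
\end{lemma}

\begin{proof}
For hyperbolic $G$ this follows from the Morse lemma and the thinness of geodesic polygons. In general we use three facts. All distances are word distances.
\begin{enumerate}
\item The vertices of a relative geodesic lie uniformly close to any $L$-segment with the same endpoints \cite[Lemma 8.8]{hruska}.
\item Each vertex on a side of a relative geodesic triangle is uniformly close to a vertex on another side \cite[Theorem 3.26]{osin}.
\item An $L$-segment with endpoints near a peripheral coset stays near that coset \cite[Lemma 4.15]{DS}.
\end{enumerate}
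Let $x,y$ be the endpoints of $J$. The rest of the polygon is a path from $x$ to $y$ made of at most $Z+1$ segments. By (1) and (2) there is $C=C(L,Z)$ such that each vertex $v$ of a relative geodesic from $x$ to $y$ is within $C$ of $J$ and within $C$ of this path.

Take $D_0>2C$. Then $v$ is within $C$ of one of the two remaining parts of the side containing $J$. Hence $v$ is within $C(2L+1)$ of $x$ or of $y$. So some edge or vertex of the relative geodesic comes this close to both $x$ and $y$. It follows that $x$ and $y$ lie within a bounded distance of a single peripheral coset. Apply (3), and enlarge $D_0$.
\end{proof}

Let $\overline G=G\cup\p G$ be the Bowditch compactification, with a fixed compatible metric $\varrho$.

\begin{lemma}\label{lemma:karlsson}
Fix quasi-geodesic constants and $\epsilon>0$. There is $R$ such that every quasi-geodesic in $G$ with these constants that avoids $B(R)$ has $\varrho$-diameter less than $\epsilon$.
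\end{lemma}

\begin{proof}
This is the lemma of Karlsson \cite{karlsson}. By Gerasimov \cite{gerasimov}, for some $\lambda<1$ the identity of $G$ extends to a continuous map from the Floyd completion with scaling function $\lambda^r$ to $\overline G$. A quasi-geodesic has $O(r)$ vertices in $B(r)$. So if it avoids $B(R)$, its Floyd length is $O(\sum_{r\geq R}r\lambda^r)$.
\end{proof}

\subsection{Finitely supported cochains}

Let $R$ be a non-zero commutative ring. A group $K$ has \emph{type $\FP_n(R)$} if the trivial module $R$ has a free $RK$-resolution $P_*$ with $P_0,\dots,P_n$ finitely generated. It has type $\FP_\infty(R)$ if this holds for all $n$. It has type $\FP(R)$ if, in addition, its cohomological dimension over $R$ is finite.

Choose an $RK$-basis of each $P_i$. The translates of the basis elements form an $R$-basis, whose members we call \emph{cells}. A \emph{cochain} is an $R$-linear map $P_i\to R$. For $i\leq n$, the cochains that vanish on all but finitely many cells form the module $\Hom_{RK}(P_i,RK)$ \cite[VIII.7.4]{brown}. Thus $H^n(K;RK)$ is the module of finitely supported $n$-cocycles, modulo coboundaries of finitely supported cochains.

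\begin{lemma}\cite[VIII.6.7]{brown}\label{lemma:top}
If $K$ has type $\FP(\Q)$ and rational cohomological dimension $n$, then $H^n(K;\Q K)\neq0$.
\end{lemma}

A subgroup of a hyperbolic group acts with finite stabilizers on a contractible finite-dimensional Rips complex. So for such a subgroup, type $\FP_\infty(\Q)$ implies type $\FP(\Q)$.

\section{Transport between cosets}

In this section $G$ is any finitely generated group, and $K$ is a commensurated subgroup of type $\FP_n(R)$.

\begin{notation}
Let $P_*$ be a resolution as above, and put $E_*=RG\otimes_{RK}P_*$. Its cells are the elements $g\otimes e$, where $g\in G$ and $e$ is one of the chosen basis elements. We say that $g\otimes e$ is \emph{located} at $g$. For a vertex $q$ of $\cQ$, the cells located in $q$ span a subcomplex $E^q$, which is a free resolution of $R$ over the stabilizer of $q$. The complex $E^q$ is a translate of $P_*$.

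A linear map between such complexes has \emph{displacement at most $D$} if it sends each cell to a combination of cells located within distance $D$. We impose this condition only when the source and target degrees are both at most $n$. A map defined on $E^q$ has finite displacement if it is equivariant under a finite-index subgroup of the stabilizer of $q$. Composition with a map of finite displacement preserves finitely supported cochains.
\end{notation}

For each oriented edge $e=(q,q')$, both $E^q$ and $E^{q'}$ are free resolutions of $R$ over the stabilizer of $e$. So there is a chain map $\tau_e\colon E^q\to E^{q'}$ that induces the identity of $R$ and is equivariant under this stabilizer. Choose $\tau_e$ for one edge in each orbit, and extend by translation. Then there is a constant $L\geq1$ such that $\p$ and all the maps $\tau_e$ have displacement at most $L$. We fix this constant until the end of Section~\ref{sec:quot}.

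For an edge path $c$, let $\tau_c$ be the composition of the maps $\tau_e$ along $c$.

\begin{lemma}\label{lemma:transport}
Let $c$ be an edge path from $q$ to $q'$.
\begin{enumerate}
\item In degrees at most $n$, the map $\tau_c$ sends a cell located at $x$ to a combination of cells located at ends of $L$-lifts of $c$ that start at $x$.
\item If $q=q'$, then $\tau_c-1=\p h+h\p$ for a map $h$ of finite displacement.
\item If $u$ is a finitely supported $n$-cocycle on $E^{q'}$ representing a non-zero class, then $u\tau_c$ is such a cocycle on $E^q$.
\end{enumerate}
\end{lemma}

\begin{proof}
Statement (1) holds by the choice of $L$. In (2), the maps $\tau_c$ and $1$ are equivariant under the pointwise stabilizer of $c$, and both induce the identity of $R$. So they are equivariantly chain homotopic.

For (3), let $\bar c$ be the reverse of $c$. If $u\tau_c$ were the coboundary of a finitely supported cochain, then so would be $u\tau_c\tau_{\bar c}$. By (2), this cocycle represents the same class as $u$.
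\end{proof}

The next proposition is the algebraic part of the proof. Let $N=n+1$, and let $p_0,\dots,p_N$ be vertices of $\cQ$. For $1\leq j\leq N$, suppose we are given chain maps $A_j,B_j\colon E^{p_j}\to E^{p_{j-1}}$ and a chain homotopy $C_j$, all of finite displacement, with
\[B_j-A_j=\p C_j+C_j\p.\]
Let $u$ be a finitely supported $n$-cocycle on $E^{p_0}$. A \emph{route} is a word $\omega\in\{A,B,C\}^N$. It determines a finitely supported cochain $u_\omega$ on $E^{p_N}$, obtained by composing $u$ with the corresponding maps. For example, if $N=3$ then $u_{BCA}=uB_1C_2A_3$. The degree of $u_\omega$ is $n$ minus the number of letters $C$ in $\omega$.

Let $\cA_j\subset G$ be the set of locations of cells on which some $u_\omega$ with $\omega_j=A$ is non-zero. Define $\cB_j$ in the same way, using routes with $\omega_j=B$.

\begin{prop}\label{prop:glue}
If $uA_1\cdots A_N$ represents a non-zero class, then for some $j$ there are points $x\in\cA_j$ and $x'\in\cB_j$ with $d(x,x')\leq2NL$.
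\end{prop}

\begin{proof}
Suppose not, and write $V=E^{p_N}$. Let $\cI$ be the chain complex of an interval, with generators $a,b$ in degree $0$ and $c$ in degree $1$, where $\p c=b-a$. The formulas
\[a\otimes z\mapsto A_jz,\qquad b\otimes z\mapsto B_jz,\qquad c\otimes z\mapsto C_jz\]
define a chain map $\cI\otimes E^{p_j}\to E^{p_{j-1}}$. Composing these maps gives a chain map
\[\Theta\colon\cI^{\otimes N}\otimes V\to E^{p_0},\]
in which the $j$th tensor factor selects one of $A_j,B_j,C_j$.

Let $\psi_j\colon V\to V$ fix the cells located within distance $NL$ of $\cA_j$ and send all other cells to zero. Define $S_j\colon V\to\cI\otimes V$ by
\begin{align*}
S_jz&=a\otimes z+\p(c\otimes\psi_jz)+c\otimes\psi_j\p z\\
&=a\otimes(1-\psi_j)z+b\otimes\psi_jz+c\otimes(\psi_j\p-\p\psi_j)z.
\end{align*}
The first line shows that $S_j$ is a chain map, homotopic to $z\mapsto a\otimes z$ through $z\mapsto c\otimes\psi_jz$. Apply $S_1,\dots,S_N$ in turn to the factor $V$. This gives a chain map $S\colon V\to\cI^{\otimes N}\otimes V$ homotopic to $z\mapsto a\otimes\dots\otimes a\otimes z$. The components of the homotopy are built from $\p$ and the $\psi_j$, so they have finite displacement. Therefore $u\Theta S$ and $uA_1\cdots A_N$ differ by the coboundary of a finitely supported cochain.

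It remains to show that $u\Theta S=0$. For an $n$-cell $z$, the second line above gives
\[u\Theta S(z)=\sum_\omega\pm\,u_\omega(z_\omega).\]
Here $z_\omega$ is obtained from $z$ by applying $N$ operators in turn. The $j$th operator is $1-\psi_j$, $\psi_j$, or $\psi_j\p-\p\psi_j$, according as $\omega_j$ is $A$, $B$, or $C$. Each has displacement at most $L$. There are three cases.
\begin{itemize}
\item Some $\omega_j$ is $A$. After the $j$th operator, all cells are farther than $NL$ from $\cA_j$. So no cell of $z_\omega$ is located in $\cA_j$, and $u_\omega(z_\omega)=0$.
\item Some $\omega_j$ is $B$. Then all cells of $z_\omega$ are within $2NL$ of $\cA_j$. By assumption none is located in $\cB_j$, and $u_\omega(z_\omega)=0$.
\item Every $\omega_j$ is $C$. Then $z_\omega$ has degree $n-N=-1$, so $z_\omega=0$.
\end{itemize}
Thus $uA_1\cdots A_N$ represents the zero class, a contradiction.
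\end{proof}

\section{The structure of quotients}\label{sec:quot}

\subsection{Triangles in the coset graph}

\begin{thm}\label{thm:rel}
Let $G$ be hyperbolic relative to $\cP$, and let $K$ be a commensurated subgroup with coset graph $\cQ$. Suppose that $K$ has type $\FP_n(R)$ and $H^n(K;RK)\neq0$. Then there are constants $D$ and $M$ with the following property.

Let $I$ be a subsegment of a side of a geodesic triangle in $\cQ$, at distance greater than $D$ from the other two sides. Then the vertices of $I$ can be partitioned into at most $M$ subsegments, each lying within distance $D$ of the image of a peripheral coset.
\end{thm}

\begin{proof}
We may assume that $\cQ$ is infinite. Let $u$ be a finitely supported $n$-cocycle on $P_*$ representing a non-zero class, and let $D_u$ be the diameter of the set of locations of its support. Put
\[N=n+1,\qquad Z=2N(5N+3)+2,\qquad D_0=D_0(L,Z),\]
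\[D=D_0+D_u+2NL+1,\qquad M=4N(4D+1)+1,\]
where $D_0$ is given by Lemma~\ref{lemma:polygon} and is taken to be an integer. Call a subsegment \emph{peripheral} if it lies within $D$ of the image of a peripheral coset. A single vertex is peripheral.

Suppose the conclusion fails for a subsegment $I$ of a side $\sigma$ of a triangle $T$. Regard $T$ as a closed edge path based at an endpoint $p$ of $\sigma$. By Lemma~\ref{lemma:transport}(2), there is a chain homotopy $h$ from the identity to $\tau_T$ of some finite displacement $D_T$.

\medskip
\noindent\textbf{Step 1: Placing $N$ copies of the triangle.}
Let $g_1=1$ and $Y_1=T_1=T$. For $2\leq j\leq N$, choose a translate $T_j=g_jT$ at distance greater than $D+D_T$ from $Y_{j-1}$. This is possible because $\cQ$ is infinite, locally finite, and vertex-transitive. Let $\gamma_j$ be a shortest path from $Y_{j-1}$ to $T_j$, and put $Y_j=Y_{j-1}\cup\gamma_j\cup T_j$.

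Delete from $g_jI$ every vertex within distance $2D$ of an endpoint of one of the paths $\gamma_k$. Since $g_jI$ is geodesic, at most $2N(4D+1)$ vertices are deleted. The remaining vertices form at most $2N(4D+1)+1$ subsegments. By the choice of $M$, one of these is not peripheral. Call it $I_j$.

We claim that each $\gamma_k$ is at distance greater than $D$ from $I_j$. If $k<j$, this holds by the choice of $T_j$. Suppose $k>j$. A point of $\gamma_k$ within $D$ of $I_j$ is within $D$ of $Y_{k-1}$. As $\gamma_k$ is a shortest path, this point is within $D$ of the initial point of $\gamma_k$. The initial point is then within $2D$ of $I_j$, contrary to the choice of $I_j$. If $k=j$, the same argument applies to the terminal point.

Let $Y$ be the union of the following geodesics:
\begin{itemize}
\item the paths $\gamma_k$;
\item for each $j$, the two sides of $T_j$ other than $g_j\sigma$;
\item for each $j$, the two subsegments of $g_j\sigma$ consisting of the points at distance at least $D$ from $I_j$.
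\end{itemize}
There are at most $5N$ of these, and each is at distance at least $D$ from every $I_j$. The part of each $T_j$ that has been kept is connected. It contains every endpoint of a path $\gamma_k$ that lies on $T_j$. Hence $Y$ is connected.

Put $p_j=g_jp\in Y$ for $1\leq j\leq N$, and put $p_0=p_1$. Choose a path $c_j$ in $Y$ from $p_j$ to $p_{j-1}$ that is a concatenation of at most $5N$ geodesics.

\medskip
\noindent\textbf{Step 2: The chain maps.}
Translate $u$ to $E^{p_0}$, and define
\[A_j=\tau_{c_j},\qquad B_j=\tau_{c_j}\tau_{T_j},\qquad C_j=\tau_{c_j}\,g_jhg_j^{-1}.\]
Then $B_j-A_j=\p C_j+C_j\p$. By Lemma~\ref{lemma:transport}(3), the cocycle $uA_1\cdots A_N$ represents a non-zero class. Proposition~\ref{prop:glue} provides an index $j$, routes $\omega$ and $\omega'$ with
\[\omega_j=A,\qquad\omega'_j=B,\]
and points $x,x'$ with $d(x,x')\leq2NL$, such that $u_\omega$ is non-zero on a cell at $x$ and $u_{\omega'}$ is non-zero on a cell at $x'$.

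\medskip
\noindent\textbf{Step 3: A polygon in $G$.}
By Lemma~\ref{lemma:transport}(1), there is a path from $x$ to the location $y$ of a cell in the support of $u$, made of stages $i=N,N-1,\dots,1$. Stage $i$ consists of
\begin{itemize}
\item an $L$-lift of $c_i$, if $\omega_i=A$;
\item an $L$-lift of $T_i$ followed by an $L$-lift of $c_i$, if $\omega_i=B$;
\item a geodesic of length at most $D_T$ starting in the coset $p_i$, followed by an $L$-lift of $c_i$, if $\omega_i=C$.
\end{itemize}
Each stage is a concatenation of at most $5N+3$ $L$-segments. In the same way, $\omega'$ gives a path from $x'$ to a point $y'$, and $d(y,y')\leq D_u$. Adding geodesics $[x,x']$ and $[y,y']$, we obtain an $L$-polygon with at most $Z$ sides.

Since $\omega'_j=B$, one side of this polygon is a lift of $g_j\sigma$. Let $J$ be the part of it that lies over $I_j$. We check that every other side projects to a set at distance greater than $D_0$ from $I_j$.
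\begin{itemize}
\item The lifts of the paths $c_i$, and of the other two sides of $T_j$, project into $Y$.
\item Stage $j$ has no further sides, because $\omega_j=A$ and $\omega_j'=B$.
\item For $i\neq j$, the lifts of $T_i$ and the geodesics of length at most $D_T$ project within $D_T$ of $T_i$. The triangle $T_i$ is farther than $D+D_T$ from $T_j$.
\item The sides $[x,x']$ and $[y,y']$ project within $2NL$ of $p_N$ and within $D_u$ of $p_0$, respectively. Both $p_N$ and $p_0$ lie in $Y$.
\end{itemize}
Since $\pi$ is $1$-Lipschitz, $J$ is at distance greater than $D_0$ from the other sides. By Lemma~\ref{lemma:polygon}, it lies within $D_0$ of a peripheral coset. Then $I_j=\pi(J)$ is peripheral, a contradiction.
\end{proof}

\subsection{Hyperbolic groups}

\begin{thm}\label{thm:hyp}
Let $G$ be a hyperbolic group, and let $K\leq G$ be a commensurated subgroup. Suppose that either
\begin{enumerate}
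\item $K$ has type $\FP_\infty(\Q)$, or
\item $K$ has type $\FP_n(R)$ and $H^n(K;RK)\neq0$, for some $n$ and some commutative ring $R$.
\end{enumerate}
Then the coset graph of $K$ is hyperbolic. If $K$ is normal, then $G/K$ is a hyperbolic group.
\end{thm}

\begin{proof}
By Lemma~\ref{lemma:top} and the remark after it, (1) implies (2). Apply Theorem~\ref{thm:rel} with trivial peripheral subgroup. The image of a peripheral coset is then a single vertex. So a subsegment of a side of a geodesic triangle that stays farther than $D$ from the other sides has at most $M(2D+1)$ vertices. Hence every vertex of a side is within $D+M(2D+1)$ of the other two sides.
\end{proof}

\begin{cor}\label{cor:alg}
Let $G$ be a hyperbolic group and let $K\triangleleft G$.
\begin{enumerate}
\item If $K$ has type $\FP_\infty(\Q)$ and $G/K$ is amenable, then $G/K$ is virtually cyclic. In particular, the kernel of a surjection $G\to\Z^k$ with $k\geq2$ never has type $\FP_\infty(\Q)$.
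\item If $G/K$ is not hyperbolic and $K$ has type $\FP_n(R)$, then $H^i(K;RK)=0$ for all $i\leq n$. In particular, if $G/K$ is not hyperbolic and $K$ is finitely generated, then $K$ is one-ended.
\end{enumerate}
\end{cor}

\begin{proof}
Amenable hyperbolic groups are virtually cyclic, which gives (1). Statement (2) is the contrapositive of Theorem~\ref{thm:hyp}(2). A finitely generated group $K$ is one-ended exactly when $H^0(K;\Z K)=H^1(K;\Z K)=0$.
\end{proof}

In terms of automorphisms, suppose $K$ has type $\FP_\infty(\Q)$ and trivial center. If the preimage in $\Aut(K)$ of a subgroup of $\Out(K)$ is hyperbolic, then that subgroup is itself hyperbolic.

\begin{cor}\label{cor:mfd}
Suppose a closed aspherical manifold with hyperbolic fundamental group is a smooth fiber bundle over a closed aspherical manifold $B$. Then $\pi_1(B)$ is hyperbolic. In particular, no closed negatively curved manifold fibers over a torus of dimension at least two.
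\end{cor}

\begin{proof}
Let $X$ be the total space. After replacing $B$ by the finite cover corresponding to the image of $\pi_1(X)$, we may assume that the fiber $F$ is connected. The long exact sequence of the bundle shows that $F$ is aspherical and that
\[1\to\pi_1(F)\to\pi_1(X)\to\pi_1(B)\to1\]
is exact. Since $F$ is a closed manifold, $\pi_1(F)$ has type $\FP(\Q)$. Apply Theorem~\ref{thm:hyp}.
\end{proof}

\begin{example}
The following examples show the range of Theorem~\ref{thm:hyp}.
\begin{enumerate}
\item[(a)] The kernel in \cite{IMM} has a finite classifying space and is not hyperbolic. So hypothesis (1) is strictly weaker than Mosher's.
\item[(b)] For every $n$ there is a hyperbolic group that surjects onto $\Z^2$ with kernel of type $F_n$ \cite{LIP}. So $\FP_\infty$ cannot be replaced by $\FP_n$ in (1), and the condition on cohomology cannot be dropped from (2).
\item[(c)] Every $\Z^k$ is the quotient of a hyperbolic group by a finitely presented normal subgroup \cite{KLI}. By Corollary~\ref{cor:alg}, for $k\geq2$ every such kernel satisfies $H^2(K;\Z K)=0$.
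\end{enumerate}
\end{example}

\subsection{Relatively hyperbolic groups}

\begin{cor}\label{cor:flats}
Let $G$ be hyperbolic relative to $\cP$, and let $\chi\colon G\to\Z^k$ be a surjection with $k\geq2$ whose kernel has type $\FP(\Q)$. Then $\chi(P)$ has finite index in $\Z^k$ for some $P\in\cP$.
\end{cor}

\begin{proof}
Choose the generating set of $G$ so that $\cQ$ is the standard Cayley graph of $\Z^k$. Suppose that every $\chi(P)$ has infinite index. Choose $v\in\Z^k$ outside the finitely many subspaces spanned by the groups $\chi(P)$, and choose $w\in\Z^k$ independent of $v$.

For large $t$, join $0$, $tv$ and $tw$ by geodesics of $\cQ$ that stay uniformly close to the straight segments. The middle third $I$ of the side from $0$ to $tv$ is at distance at least $\eta t$ from the other sides, for some constant $\eta>0$. By the choice of $v$, a subsegment of $I$ within distance $D$ of a coset of some $\chi(P)$ has length bounded independently of $t$. For large $t$ this contradicts Theorem~\ref{thm:rel}, which applies by Lemma~\ref{lemma:top}.
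\end{proof}

\section{The existence of Cannon--Thurston maps}

In this section $G$ is a non-elementary relatively hyperbolic group, and $K$ is a finitely generated subgroup with a fixed finite generating set. A \emph{$K$-path} is a translate, by an element of $G$, of an edge path in the Cayley graph of $K$. We identify a path with its sequence of vertices.

\begin{defn}
For $x,y\in K$, let $\varrho_K(x,y)$ be the infimum of the $\varrho$-diameters of $K$-paths from $x$ to $y$. This is the \emph{inner metric}, an instance of the classical Mazurkiewicz metric. The \emph{inner completion} $\widehat K$ is the completion of $(K,\varrho_K)$, and the \emph{inner boundary} is $\widehat K\smallsetminus K$.
\end{defn}

Since $\varrho\leq\varrho_K$, the inclusion extends to a continuous map $\widehat K\to\overline G$, which sends the inner boundary into $\p G$. Each element of $K$ is uniformly continuous on $\overline G$, so it acts on $\widehat K$, and the extension is equivariant. The essential question is whether $\widehat K$ is compact.

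\begin{prop}\label{prop:free}
Let $K$ be free, with a basis as generating set. The inclusion extends to a continuous map $K\cup\p K\to\overline G$ if and only if $\widehat K$ is compact. In that case $\widehat K=K\cup\p K$.
\end{prop}

\begin{proof}
The extension exists exactly when geodesics of $K$ that are far from the identity have small $\varrho$-diameter. If this holds, then the identity of $K$ extends to a continuous map $K\cup\p K\to\widehat K$. This map has compact dense image, so it is onto. It is injective because the Cayley graph of $K$ is a tree and the points of $G$ are isolated in $\overline G$.

If it fails, then there are $\epsilon>0$ and infinitely many pairwise disjoint geodesics $[x_i,y_i]$ in $K$ with $\varrho(x_i,y_i)\geq\epsilon$. Suppose $\widehat K$ is compact. Then for some $i\neq j$ the geodesics $[x_i,x_j]$ and $[y_i,y_j]$ both have $\varrho$-diameter less than $\epsilon/3$, so they are disjoint. But in a tree both contain the bridge between $[x_i,y_i]$ and $[x_j,y_j]$, a contradiction.
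\end{proof}

\begin{thm}\label{thm:CT}
Let $G$ be a non-elementary relatively hyperbolic group, and let $K$ be an infinite finitely generated commensurated subgroup. Then the inner completion of $K$ is compact, and the inclusion extends to a continuous $K$-equivariant map from the inner boundary of $K$ onto the Bowditch boundary of $G$.
\end{thm}

\begin{proof}
The limit set of $K$ is non-empty, closed, and $G$-invariant, so it is all of $\p G$. It therefore suffices to prove that $(K,\varrho_K)$ is totally bounded. The group $K$ contains a loxodromic element \cite{tukia}, and loxodromic elements are undistorted in $G$ \cite{osin}. Reading the powers of this element gives, through every $z\in G$, a bi-infinite $K$-path that is a uniform quasi-geodesic of $G$. We call its two halves the \emph{standard rays} at $z$.

Adjacent cosets of $K$ are at uniformly bounded Hausdorff distance. So there is $L\geq1$ with the following property. If $q$ and $q'$ are equal or adjacent cosets, every finite or infinite $K$-path in $q$ is followed, at Hausdorff distance at most $L$, by a $K$-path in $q'$. For a ray, we may also prescribe the new initial point to be any point of $q'$ within distance one of the old one.

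Iterating along a geodesic of $\cQ$ from $q$ to the coset $K$ turns a $K$-path $\ell$ in $q$ into a $K$-path $\ell^\downarrow$ in $K$. Every vertex of $\ell^\downarrow$ is the end of an $L$-lift of this geodesic that starts on $\ell$. Every vertex of $\ell$ is the start of such a lift that ends on $\ell^\downarrow$.

Fix $\epsilon>0$. By Lemma~\ref{lemma:karlsson}, choose $R>L$ so that $L$-segments and standard rays avoiding $B(R-L)$ have $\varrho$-diameter less than $\epsilon$. Choose an integer $R_1>R$ so that for $z\notin B(R_1-1)$, at least one standard ray at $z$ avoids $B(R)$. Put $W=B((L+1)R_1)$. If a lift as above meets $B(R_1)$, then at most $R_1$ of its steps remain, so it ends in $W$. Therefore
\begin{equation}\label{eq:descent}
\text{every vertex of $\ell^\downarrow$ lies in $W$ or within $\varrho$-distance $\epsilon$ of $\ell$.}
\end{equation}

Let $x\in K\smallsetminus W$. Follow a geodesic $x=z_0,z_1,\dots,z_m$ toward the identity until $d(1,z_m)=R_1$. For $i<m$, let $r_i$ be a standard ray at $z_i$ that avoids $B(R)$. Let $r_i'$ be a $K$-path starting at $z_{i+1}$ that follows $r_i$ at Hausdorff distance at most $L$. Define $\ell_i$ to be the reverse of $r'_{i-1}$ followed by $r_i$, omitting the undefined half when $i=0$ or $i=m$. Each $\ell_i$ lies in the coset of $z_i$ and within $\varrho$-distance $3\epsilon$ of $x$.

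The path $\ell_0^\downarrow=\ell_0$ contains $x$. The path $\ell_m^\downarrow$ meets $W$, since $z_m\in B(R_1)$. The terminal ray of $\ell_i^\downarrow$ and the initial ray of $\ell_{i+1}^\downarrow$ are both at finite Hausdorff distance from $r_i$. So they are joined by $K$-paths of bounded length arbitrarily far from the identity. We choose one of $\varrho$-diameter less than $\epsilon$ that avoids $W$.

By \eqref{eq:descent}, these pieces give a $K$-path from $x$ to $W$ each of whose vertices lies in $W$ or within $\varrho$-distance $5\epsilon$ of $x$. Stop just before it first enters $W$. This shows that $x$ is within $\varrho_K$-distance $10\epsilon$ of a neighbor of the finite set $W\cap K$. Hence $(K,\varrho_K)$ is totally bounded.
\end{proof}

\begin{remark}
Let $K$ be an infinite, finitely generated, virtually free normal subgroup of a $\CAT(0)$ group with isolated flats. A finite-index free subgroup of $K$ is commensurated. So by Proposition~\ref{prop:free} and Theorem~\ref{thm:CT}, the Cannon--Thurston map from $\p K$ to the Bowditch boundary exists, with no hypothesis on cusps. By \cite{BCGGS}, the corresponding map to the visual boundary does not exist.
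\end{remark}

\begin{thebibliography}{99}

\bibitem{BR} O. Baker and T. Riley, \emph{Cannon--Thurston maps do not always exist}, Forum Math. Sigma 1 (2013), e3.

\bibitem{BCGGS} B. Beeker, M. Cordes, G. Gardam, R. Gupta, and E. Stark, \emph{Cannon--Thurston maps for $\CAT(0)$ groups with isolated flats}, arXiv:1810.13285.

\bibitem{brown} K. Brown, \emph{Cohomology of groups}, Graduate Texts in Mathematics 87, Springer, 1982.

\bibitem{CT} J. Cannon and W. Thurston, \emph{Group invariant Peano curves}, Geom. Topol. 11 (2007).

\bibitem{DS} C. Dru\c{t}u and M. Sapir, \emph{Tree-graded spaces and asymptotic cones of groups}, Topology 44 (2005).

\bibitem{gerasimov} V. Gerasimov, \emph{Floyd maps for relatively hyperbolic groups}, Geom. Funct. Anal. 22 (2012).

\bibitem{hruska} G. C. Hruska, \emph{Relative hyperbolicity and relative quasiconvexity for countable groups}, Algebr. Geom. Topol. 10 (2010).

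\bibitem{HK} G. C. Hruska and B. Kleiner, \emph{Hadamard spaces with isolated flats}, Geom. Topol. 9 (2005).

\bibitem{IMM} G. Italiano, B. Martelli, and M. Migliorini, \emph{Hyperbolic $5$-manifolds that fiber over $S^1$}, Invent. Math. 231 (2023).

\bibitem{KK} M. Kapovich and B. Kleiner, \emph{Coarse Alexander duality and duality groups}, J. Differential Geom. 69 (2005).

\bibitem{karlsson} A. Karlsson, \emph{Free subgroups of groups with nontrivial Floyd boundary}, Comm. Algebra 31 (2003).

\bibitem{KLI} R. Kropholler and C. Llosa Isenrich, \emph{Finitely presented kernels of homomorphisms from hyperbolic groups onto free abelian groups of arbitrary rank}, preprint, 2023.

\bibitem{LMM} N. Lazarovich, A. Margolis, and M. Mj, \emph{Commensurated hyperbolic subgroups}, Trans. Amer. Math. Soc. 377 (2024).

\bibitem{LIP} C. Llosa Isenrich and P. Py, \emph{Groups with exotic finiteness properties and complex Morse theory}, preprint, 2023.

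\bibitem{luck} W. L\"uck, \emph{$L^2$-invariants: theory and applications to geometry and $K$-theory}, Springer, 2002.

\bibitem{margolis} A. Margolis, \emph{The geometry of groups containing almost normal subgroups}, Geom. Topol. 25 (2021).

\bibitem{mitra} M. Mitra, \emph{Cannon--Thurston maps for hyperbolic group extensions}, Topology 37 (1998).

\bibitem{mjsardar} M. Mj and P. Sardar, \emph{A combination theorem for metric bundles}, Geom. Funct. Anal. 22 (2012).

\bibitem{mosher} L. Mosher, \emph{Hyperbolic extensions of groups}, J. Pure Appl. Algebra 110 (1996).

\bibitem{osin} D. Osin, \emph{Relatively hyperbolic groups: intrinsic geometry, algebraic properties, and algorithmic problems}, Mem. Amer. Math. Soc. 179 (2006).

\bibitem{pal} A. Pal, \emph{Relatively hyperbolic extensions of groups and Cannon--Thurston maps}, Proc. Indian Acad. Sci. Math. Sci. 120 (2010).

\bibitem{rips} E. Rips, \emph{Subgroups of small cancellation groups}, Bull. London Math. Soc. 14 (1982).

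\bibitem{tukia} P. Tukia, \emph{Convergence groups and Gromov's metric hyperbolic spaces}, New Zealand J. Math. 23 (1994).

\end{thebibliography}

\end{document}
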